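# Global Existence Uniform in the Mach Number and the Global-in-Time Incompressible Limit for Gravity Water Waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional, infinitely deep compressible liquid with a free surface, moving under gravity with constant sound speed $c$. Small, localized, prepared irrotational data are shown to generate global smooth solutions, with a smallness threshold and decay estimates independent of $c\ge1$. As $c\to\infty$, these solutions converge to an incompressible water wave uniformly for $0\le t<\infty$, at a polynomial rate. For the free surface the convergence holds in $L^2$. Every sufficiently small, smooth, localized incompressible wave is obtained in this way. The proof combines an energy estimate for corrected Alinhac good unknowns with a space-time frequency decomposition that separates surface waves from sound.

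## 1 Introduction

Let a liquid fill $\mathcal D_t=\{X=(x,z)\in\mathbb R^2\times\mathbb R:z<\eta(t,x)\}$. With unit gravity and no surface tension, its motion is governed by
$$
\begin{cases}
\rho D_tu=-\nabla p-\rho e_3,\quad D_t\rho+\rho\operatorname{div}u=0,\quad p=c^2(\rho-1)&\text{in }\mathcal D_t,\\
p=0,\quad \partial_t\eta=u\cdot\mathbf n&\text{on }z=\eta .
\end{cases}\tag{1.1}
$$
Here $D_t=\partial_t+u\cdot\nabla$ and $\mathbf n=(-\nabla_x\eta,1)$. We call $\mu=1/c\in(0,1]$ the Mach number.

**Enthalpy and potential.** Define the enthalpy $h$ by $\rho=e^{\mu^2h}$, and put $q=h+z$ and $w=-D_th$. Then (1.1) reads
$$
D_tu+\nabla q=0,\quad \operatorname{div}u=\mu^2w\quad\text{in }\mathcal D_t,\qquad q=\eta,\quad\partial_t\eta=u\cdot\mathbf n\quad\text{on }z=\eta.\tag{1.2}
$$
For $\mu=0$ this is the incompressible water wave system. The state of rest is $(u,q,\eta)=0$, with density $e^{-\mu^2z}$. We study irrotational flows, for which
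$$
u=\nabla\phi,\qquad q=-\phi_t-\tfrac12|u|^2,\qquad w=\phi_{tt}+\phi_z+\partial_t|u|^2+\tfrac12u\cdot\nabla|u|^2 .\tag{1.3}
$$

**Compatibility conditions and prepared data.** The data $(\eta,\phi,\phi_t)|_{t=0}$ determine all time derivatives at $t=0$ through the equations. They are *compatible* if $D_t^jh|_{t=0}$ vanishes on the surface for all $j\ge0$. Fix $\delta=10^{-3}$ and let $\Omega=x_1\partial_2-x_2\partial_1$. We call the data *admissible of size $\varepsilon$* if they are smooth, compatible, have bounded support, and satisfy
$$
|\Gamma\phi(0,X)|\le\varepsilon\langle X\rangle^{-2+\delta}e^{\mu z},\qquad |\Gamma\eta(0,x)|\le\varepsilon\langle x\rangle^{-2+\delta}\tag{1.4}
$$
for every product $\Gamma$ of at most $N_0$ of the fields $\partial_t,\partial_1,\partial_2,\partial_z,\Omega$. Here $N_0$ is a large absolute constant. The size of the support is unrestricted. Bounding time derivatives independently of $\mu$ is the same kind of preparation as in [LL, Lu].

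### 1.1 History and background

Local existence for a compressible liquid is due to Lindblad [Li] in bounded domains and to Trakhinin [Tr] in unbounded ones. See also [CHS, GLL] and the recent low regularity theory [TLZ]. C. Luo and J. Zhang [LZ1] treated gravity water waves with vorticity without Nash–Moser iteration. The pressure law in (1.1) is the case $\gamma=1$ of their family.

The incompressible limit on a fixed time interval was justified by Lindblad–Luo [LL], Luo [Lu] and Luo–Zhang [LZ2]. Steady compressible waves are constructed in [RW].

For $\mu=0$, small localized data give global solutions by Germain–Masmoudi–Shatah [GMS] and Wu [Wu]. The localization was weakened by Zheng [Zh] and removed by Ifrim–Pineau–Tataru [IPT]. Lindblad and Luo [LL] raised the possibility of long time existence for slightly compressible liquids, and the weighted estimates of [Lu] were developed as a step toward it.

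This does not follow from the incompressible theory by perturbation. Without gravity, arbitrarily small sound waves can form singularities [Si, CM]. Moreover, surface waves keep producing sound however well the data are prepared, as Longuet-Higgins observed [LH].

### 1.2 The main results

**Theorem 1.1 (Global existence, uniformly in $\mu$).** There are absolute constants $N_0,\varepsilon_0,C$ such that, for every $\mu\in(0,1]$, admissible data of size $\varepsilon\le\varepsilon_0$ generate a global smooth solution of (1.1). It is unique among smooth solutions whose support is bounded on bounded time intervals. For $t\ge0$,
$$
|\eta|+|u|+|\nabla h+e_3|\le \frac{C\varepsilon}{(1+t+|x|)^{99/100}\langle x\rangle^{1/100}},
$$
$$
\|\eta(t)\|_{L^2}\le C\varepsilon,\qquad\int_0^t\|(u,\eta)\|_{W^{3,\infty}}\le C\varepsilon\log(2+t).
$$
In particular, the Rayleigh–Taylor sign condition holds for all time.

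**Theorem 1.2 (Incompressible limit, uniformly in time).**

(a) Let $(\eta^\mu,u^\mu)$ be solutions as in Theorem 1.1, and suppose that, as $\mu\to0$,
$$
d_\mu:=\|\eta^\mu(0)-\eta_0\|_{L^2}+\|u^\mu(0)-u_0\|_{L^2(\mathcal D_0^\mu\cap\{z<\eta_0\})}\to0 .
$$
Then (1.2) with $\mu=0$ has a global classical solution $(\eta^0,u^0)$ with data $(\eta_0,u_0)$, and
$$
\sup_{t\ge0}\Big(\|\eta^\mu-\eta^0\|_{L^2\cap L^\infty}+\|u^\mu-u^0\|_{L^\infty(\mathcal D^\mu_t\cap\mathcal D^0_t)}\Big)\le C(\mu+d_\mu)^{\delta/10}.
$$

(b) There are $N_1$ and $\varepsilon_*,\mu_*>0$ with the following property. Let $\eta_0,\psi_0$ be smooth, with $|\partial_x^\alpha\Omega^l(\eta_0,\psi_0)|\le\varepsilon_*\langle x\rangle^{-2}$ for $|\alpha|+l\le N_1$. Let $u_0$ be the gradient of the decaying harmonic function in $\{z<\eta_0\}$ with trace $\psi_0$. Then for all $\mu\le\mu_*$ there are admissible data of size $\varepsilon_0$ with $d_\mu\le C\mu^{1/4}$.

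### 1.3 Novelty, comparison with existing results, and scope

The existence and limit theorems for (1.1) quoted above are local in time. Theorem 1.1 answers the question of [LL, Lu] for constant sound speed, with infinite lifespan and an amplitude that does not shrink as $c\to\infty$. The incompressible global theorem is not used in the proof. A version of it, with scattering, comes out in the limit.

The $L^2$ statement in Theorem 1.2 is not a consequence of decay, since a linear wave does not decay in $L^2$. It holds because compressibility leaves the dispersion relation of surface waves exactly unchanged, so that no phase error accumulates.

Unlike [LZ1], we require zero vorticity and constant sound speed. For $\gamma>1$ sound is refracted back to the surface, and our argument does not apply. The exponents are not optimized.

**List of notations.**

- Implicit constants are independent of $\mu$, $\varepsilon$ and the time interval. Integers $1\ll M\ll N$ are fixed in Section 5, and $N_0=3N$. The exponent $C$ in $\langle\nu\rangle^C$ is independent of $M$ and $N$.
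- $P=(t,x)$ has dual variable $(\tau,\xi)$, and $\Lambda=|\xi|^{1/2}$.
- $\chi_0$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
- $[Z,f,g]=Z(fg)-(Zf)g-fZg$.

## 2 Strategy of the proof and some auxiliary results

### 2.1 An overview of the proof

Section 3 bounds high norms by $\varepsilon\exp(C\int A\,dt)$, where $A(t)$ is a low order $L^\infty$ norm. The main task is then to show that $\int_0^tA\lesssim\varepsilon\log(2+t)$. In this task we may lose derivatives.

We rewrite the problem in the flat half space. By (1.3), its only essential quadratic term is $\partial_t|u|^2$. The linear solution operator is singular on the acoustic hyperboloid and on the set
$$\Sigma=\{\tau^2=|\xi|\ge\mu^2/2\},$$
which carries the surface waves. The two sets touch at the edge of $\Sigma$ (see also [AT, Proposition 2.2]).

The acoustic part decays integrably. Near the surface it essentially obeys a Dirichlet condition, and at depth its amplitude is reduced by the growth of the density. Stratification thus produces a Klein–Gordon structure, as the electric field does in Guo's work [Gu] on the Euler–Poisson system. Here the mass vanishes as $\mu\to0$, so every estimate must be uniform across the horizontal length scales $1$, $c$ and $c^2$.

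Near $\Sigma$ we use the absence of three-wave resonances, as in [GMS]. The normal form transformation of Shatah [Sh] is replaced by modulation cutoffs in the spirit of Bourgain [Bo]. There is no scaling symmetry, and only translations and $\Omega$ are commuted with the equations.

### 2.2 The basic energy identity and local existence

**Lemma 2.1.** Let $(u,h,\eta)$ solve (1.2) with $0\le\mu\le1$. Suppose that $U,H,\zeta$ decay at infinity and satisfy
$$
\begin{aligned}
&D_tU+\nabla H=R_1,&&\mu^2D_tH+\rho^{-1}\operatorname{div}(\rho U)=R_2&&\text{in }\mathcal D_t,\\
&H=a\zeta,&&(\partial_t+V\cdot\nabla_x)\zeta=U\cdot\mathbf n+R_3&&\text{on }z=\eta .
\end{aligned}
$$
Then $E=\int_{\mathcal D_t}\rho(|U|^2+\mu^2H^2)+\int_{\mathbb R^2}a\zeta^2$ satisfies
$$
E'=2\int_{\mathcal D_t}\rho(U\cdot R_1+HR_2)+\int_{\mathbb R^2}\Big(2a\zeta R_3+\big(a_t+\operatorname{div}_x(aV)\big)\zeta^2\Big).
$$

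*Proof.* We have $\frac d{dt}\int\rho G=\int\rho D_tG$, and $\rho=1$ on the surface. The boundary flux $-2\int HU\cdot\mathbf n\,dx$ cancels the corresponding term in $\frac d{dt}\int a\zeta^2$. ∎

The lemma applies to $(U,H,\zeta)=(u,q,\eta)$ with $a=1$, $V=R_1=R_3=0$ and $R_2=\mu^2u\cdot\nabla q$. Performing this computation on shrinking balls shows that a smooth disturbance enters the state of rest with speed at most $c+\sup|u|$.

Repeated use of the equations gives
$$
D_t^{2i}h=c^{2i}\Delta^ih+\cdots,\qquad D_t^{2i+1}h=-c^{2i+2}\Delta^{i+1}\phi+\cdots.\tag{2.1}
$$
The omitted terms in $D_t^jh$ are polynomials in spatial derivatives of $(h,u)$ of order less than $j$. Hence the compatibility conditions can be solved successively for the even order transversal derivatives of $h$ and $\phi$ at the boundary.

**Lemma 2.2.** Smooth compatible data with bounded support and $\partial_zh\le-\frac12$ generate a smooth irrotational solution with bounded support on a short time interval.

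*Proof.* We use Lindblad's theorem [Li]. It concerns the problem without gravity, for a smooth strictly increasing pressure law vanishing at a positive density. If the initial domain is smooth and diffeomorphic to a ball, the data are smooth and compatible to all orders, and the outward normal derivative of $p$ is strictly negative, then there is a smooth local solution. Constant gravity is removed by the change of frame $z\mapsto z+t^2/2$.

Let the data be at rest outside the ball $B_R$. Choose a smooth domain, diffeomorphic to a ball, which agrees with $\mathcal D_0$ in $B_{3R}$. Put $u=0$ outside $B_R$. On the boundary outside $B_R$ prescribe $h=0$, outward normal derivative $-1$, and vanishing higher odd normal derivatives.

The odd compatibility conditions hold there by time reversal, and (2.1) determines the even normal derivatives. On the flat part these are the derivatives of $-z$. Borel's lemma therefore gives compatible data, with $h>0$ inside, which agree with ours in $B_{2R}$.

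For a short time the resulting solution is at rest near $|X|=3R/2$, and we continue it outside by the state of rest. The vorticity is transported, so it stays zero. ∎

### 2.3 Function spaces

To encode $\Omega$, replace each scalar unknown $G(t,x,z)$ by $G(t,R_\theta x,z)$, where $R_\theta$ is the rotation by $\theta\in S^1$. The equations hold for every $\theta$, and $\partial_\theta$ corresponds to $\Omega$. We call scalar functions of this form *equivariant*.

Let $|G|_\theta$ denote the norm in the algebra $H^4(S^1_\theta)$. It is radial in $x$ when $G$ is equivariant. All norms below are taken of $|G|_\theta$. Put
$$W=\langle P\rangle^{-1+10\delta}\langle x\rangle^{-10\delta},$$
and define, with $I$ ranging over bounded time intervals,
$$
\begin{aligned}
\|G\|_{\mathcal S}&=\|W^{-1}G\|_{L^\infty}+\|G\|_{L^\infty_tL^2_x}+\sup_I\frac{\|G\|_{L^1_IL^\infty_x}}{\log(2+|I|)},\\
\|G\|_{\mathcal W}&=\|\langle P\rangle^{-\delta}W^{-1}G\|_{L^\infty}+\|\langle t\rangle^{1/2-6\delta}G\|_{L^2_tL^\infty_x},\\
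\|G\|_{\mathcal X^M}&=\sum_{|\alpha|\le M}\|\langle P\rangle^{-\delta}W^{-2}\partial_{t,x}^\alpha G\|_{L^\infty},\\
\|G\|_{\mathcal H}&=\|\langle P\rangle^{1/2-2\delta}G\|_{L^2},\qquad \|G\|_{\mathcal Y}=\|\langle P\rangle^{1-9\delta}G\|_{L^1_tL^2_x}.
\end{aligned}
$$
Note that $\langle P\rangle^{-1-\delta}\in\mathcal S$, $\ \langle P\rangle^{2\delta}W^3\in\mathcal Y$, and
$$\langle P\rangle^{1-6\delta}W^2\in L^\infty_tL^2_x.\tag{2.2}$$

**Lemma 2.3.**

(i) Let $K$ be supported in $\{|x|\le L,\ |t|\lesssim1+L\}$, with $\sup_x\int|K|dt\le L^{-2}$. If $a,b\ge0$ and $a+b<2$, then
$$|K|*(\langle P\rangle^{-a}\langle x\rangle^{-b})\lesssim(L+\langle P\rangle)^{-a}(L+\langle x\rangle)^{-b}.$$

(ii) Centered averages over intervals in $t$, or discs in $x$, are uniformly bounded on $\mathcal S$ and $\mathcal W$.

(iii) We have
$$\|G\|_{\mathcal W}\lesssim\|G\|_{\mathcal S}^{1-\delta/4}\|\langle t\rangle^{-1}G\|_{L^\infty}^{\delta/4}\lesssim\|G\|_{\mathcal S},\qquad\|\langle P\rangle^\delta FG\|_{\mathcal Y}\lesssim\|F\|_{\mathcal W}\|G\|_{\mathcal H}.$$

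(iv) If the supremum of a multiplier $m(\tau,\xi)$, and its variation on each line parallel to a coordinate axis, are at most $B$, then its norm on $\mathcal H$ is $O(B)$.

*Proof.* (i) If $\langle P\rangle\gg1+L$, the first factor is essentially constant on the region of integration. Otherwise, bound the integrand by $\langle x\rangle^{-a-b}$.

(ii) For the pointwise norms use (i) in $x$, and the same argument in $t$, where the exponent is less than $1$. For the weighted $L^2_t$ norm, use that $\langle t\rangle^{1-12\delta}$ is an $A_2$ weight. The other norms are translation invariant.

(iii) Let $S$ and $B$ be the two norms on the right of the first inequality. The pointwise bound follows by taking a geometric mean. For $g=\sup_x|G|_\theta$, write $g^2=g\cdot g^{1-\delta/2}g^{\delta/2}$ to get
$$\int_{\langle t\rangle\sim R}g^2\lesssim S^{2-\delta/2}B^{\delta/2}R^{-1+11\delta}\log(2+R).$$
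This is summable over dyadic $R$ against $R^{1-12\delta}$. For the product, the pointwise bound in $|x|\ge\langle t\rangle$ gives $\|\langle P\rangle^{1/2-6\delta}F\|_{L^2L^\infty}\lesssim\|F\|_{\mathcal W}$. Now use Hölder's inequality.

(iv) Treat the weights $|t|^s,|x_1|^s,|x_2|^s$, with $s=\frac12-2\delta$, separately, using Plancherel's theorem in the other two variables. A function of bounded variation is a superposition of step functions, and the Hilbert transform is bounded on $L^2(|t|^{2s}dt)$. ∎

A *$\nu$-symbol* is a function $m(\tau/\nu,\xi/\nu^2)$ with $m$ in a bounded subset of $C_c^\infty$. Its kernel is dominated by a rapidly convergent sum of averages over the boxes $|t|\le2^j/\nu$, $|x|\le2^j/\nu^2$. We write $\mathrm{Av}_\nu$ for such a sum. When $\nu>1$, we enlarge the boxes before using (i), at a cost $\langle\nu\rangle^C$.

### 2.4 A dispersive estimate

Let $\Lambda_0$ be smooth, real and radial near a closed annulus that avoids the origin. Assume that $\nabla\Lambda_0$ is a nonvanishing diffeomorphism onto its image there. Let $\chi$ be a radial cutoff supported in the annulus, and set
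$$U_\nu(t)=\chi(D_x/\nu^2)e^{it\nu\Lambda_0(D_x/\nu^2)}.$$
By stationary phase, the kernel of $U_1(t)$ is
$$O(\langle t\rangle^{-1}),\quad\text{and is }O(\langle P\rangle^{-n})\text{ for every }n\text{ unless }|x|\sim|t|.\tag{2.3}$$

**Lemma 2.4.** If $G$ is equivariant and $|\vartheta|\lesssim1$, then
$$
\Big\|\nu\int\vartheta(t-s)U_\nu(t-s)G(s)\,ds\Big\|_{\mathcal S}\lesssim\nu^{2.9}\langle\nu\rangle^C\|G\|_{\mathcal Y}.
$$

*Proof.* *Step 1: Unit frequency.* Let $g$ be equivariant and supported in $|x|\lesssim r_0$. Put $\varrho=1+r_0$, $\ a=\min(1,r_0)\|g\|_2$ and $v=U_1(t)g$. Then $g_0=\chi(D)g$ satisfies $\|g_0\|_2\lesssim a$ and $\|\langle x\rangle g_0\|_2\lesssim a\varrho$.

Since $|v|_\theta$ is radial, integrating its square in the radial direction gives
$$|x|\,|v|_\theta^2\lesssim\|v\|_2\|(D_x-\Xi)v\|_2\tag{2.4}$$
for every real vector field $\Xi$. Taking $\Xi=0$ and using Bernstein's inequality, we obtain
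$$|v|_\theta\lesssim a\langle x\rangle^{-1/2}.\tag{2.5}$$

We next use (2.4) as a Klainerman–Sobolev inequality (compare [Kl]). Extend $\Lambda_0$ to a function in $C_c^\infty$. Choose a real $\Xi_0\in C_c^\infty$ with $\Xi_0(-\nabla\Lambda_0(\xi))=\xi$ on $\operatorname{supp}\chi$. The Fourier transform of $e^{-it\Lambda_0}e^{ik\cdot x/t}v$ is
$$e^{it(\Lambda_0(\xi-k/t)-\Lambda_0(\xi))}\hat g_0(\xi-k/t)=e^{-ik\cdot\nabla\Lambda_0(\xi)}\hat g_0(\xi)+O_{L^2}\big(\langle k\rangle^2a\varrho/|t|\big).$$
Integration against $\hat\Xi_0(k)$ yields $\|(D_x-\Xi_0(x/t))v\|_2\lesssim a\varrho/|t|$. Use (2.4) where $|x|\sim|t|$, and (2.3) with $\|g\|_1\lesssim a\varrho$ elsewhere. This gives
$$|v|_\theta\lesssim a\varrho^{1/2}\langle P\rangle^{-1}\quad\text{if }\langle P\rangle\gg\varrho.\tag{2.6}$$

By (2.3) and the $TT^*$ argument, $\|v\|_{L^4_tL^\infty_x}\lesssim a$. Using this for $|t|\lesssim\varrho$, and (2.6) otherwise,
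$$\|v\|_{L^1_IL^\infty_x}\lesssim a\varrho^{3/4}\log(2+|I|).\tag{2.7}$$

*Step 2: Scaling.* Let $\nu\le1$. By Minkowski's inequality it suffices to treat one time slice $G(s)$, restricted to $\langle(s,x)\rangle\sim R$ and of $L^2$ norm $R^{-1+9\delta}$, provided we gain a factor $R^{-\delta}$. Its contribution is bounded by $\nu|v(\nu(t-s),\nu^2x)|_\theta$, where $v$ is as in Step 1 with
$$L=R+\nu^{-2},\qquad\varrho=\nu^2L,\qquad a\lesssim\nu^2R^{-\delta}L^{-1+10\delta}.$$
If $\langle P\rangle\lesssim L$, then (2.5) gives
$$\nu a(\nu^2\langle x\rangle)^{-10\delta}\lesssim\nu^{3-20\delta}R^{-\delta}W.$$
If $\langle P\rangle\gg L$, then (2.6) gives
$$\nu a\varrho^{1/2}(\nu^2\langle P\rangle)^{-1}\lesssim\nu^{3-20\delta}R^{-\delta}W.$$
The $L^2_x$ norm is $O(a/\nu)$, and by (2.7) the last part of the $\mathcal S$ norm is $O(a\varrho^{3/4})$. Both are $O(\nu^{3-20\delta}R^{-\delta})$.

For $\nu>1$, split at $\langle P\rangle\sim\nu^2R$ instead. Only a fixed power of $\nu$ is lost. ∎

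## 3 Energy estimates uniform in the Mach number

### 3.1 The flattened domain

Write $z=y+\sigma$, where $y\le0$ and $\sigma=\chi_0(2y)\eta$, and let $J=1+\partial_y\sigma$. In this section $\partial$ denotes derivatives in $(t,x,y,\theta)$, with $\partial_3=\partial_y$. The Eulerian derivatives are
$$\nabla_3=J^{-1}\partial_y,\qquad\nabla_j=\partial_j-(\partial_j\sigma)\nabla_3\quad(j=t,1,2,3).$$

Extend $\eta$ and $\phi(t,x,y+\sigma)$ to $t<0$ by their Taylor polynomials of degree $N+2$, multiplied by $\chi_0(2t)$. Define $u,q,w$ there by (1.3). Put
$$
A(t)=\sum_{|\alpha|\le3}\|\partial^\alpha(u,q,\eta)(t)\|_{L^\infty},
$$
$$
\mathcal N(t)^2=\sum_{|\alpha|\le N}\int_{t-1}^t\Big(\|e^{-\mu^2y/2}\partial^\alpha(u,\mu q)\|_{L^2}^2+\|\partial^\alpha\eta\|_{L^2}^2\Big).
$$
These norms include the variable $\theta$. By (1.4), negative times contribute $O(\varepsilon)$ to $A$ and $\mathcal N$.

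**Proposition 3.1.** There is $A_0>0$ such that a smooth solution on $[0,T)$ with $A\le A_0$ satisfies
$$\mathcal N(t)\lesssim\varepsilon\exp\Big(C\int_{-1}^tA\Big).$$
If $T<\infty$, the solution extends smoothly to $t=T$.

### 3.2 Proof of Proposition 3.1: corrected good unknowns

*Step 1: Products.* Let $A_t$ be the supremum over $[t-1,t]$ of the derivatives of $(u,q,\eta)$ of order at most two. Then $A_t\lesssim\int_{t-1}^tA$, and $\rho\sim e^{-\mu^2y}$.

Consider a product of at least two derivatives of $u$, $\mu q$ or $\sigma$, with a bounded coefficient. Call it *tame* if the orders $n_i$ of the factors satisfy $n_i\le N$ and $\sum(n_i-1)_+\le N$. The weighted $L^2$ norm of a tame term over $[t-1,t]$ is $O(A_t\mathcal N(t))$.

This is clear if at most one $n_i$ exceeds $1$. Otherwise $\sum(n_i-2)_+\le N-2$. We then apply the Gagliardo–Nirenberg–Moser inequality to the second derivatives on unit intervals in $y$, and sum the squares with the weight.

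*Step 2: Good unknowns.* Let $Z$ be a product of between $1$ and $N$ of the derivatives $\partial_t,\partial_1,\partial_2,\partial_\theta$. Following Alinhac [Al], as in [LZ1, LZ2], set $G^\sharp=ZG-(Z\sigma)\nabla_3G$. Applying $Z$ to $\partial_jG=\nabla_jG+\partial_j\sigma\,\nabla_3G$ gives
$$
\nabla_jG^\sharp=(\nabla_jG)^\sharp+B_j-J^{-1}(\partial_j\sigma)B_3,\qquad B_j=[Z,\partial_j\sigma,\nabla_3G].
$$
Let $H=q^\sharp=h^\sharp$. In the commutators we replace $\nabla q$ by $-D_tu$. This yields
$$
D_tu^\sharp+\nabla H=\text{tame},\qquad w^\sharp=-D_tH-u^\sharp\cdot\nabla h+\text{tame}.\tag{3.1}
$$

*Step 3: The divergence.* The energy controls only $\mu H$, so the error $R_2$ in Lemma 2.1 must contain a factor $\mu$. We have
$$J\operatorname{div}u=\sum_{j\le3}\partial_ju_j+\sum_{i\le2}(\partial_y\sigma\,\partial_iu_i-\partial_i\sigma\,\partial_yu_i).$$
Apply $Z$, and consider the terms in which both $\sigma$ and $u_i$ receive a part of $Z$. Each has the form
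$$
\partial_yf\,\partial_ig-\partial_if\,\partial_yg=\partial_y(f\partial_ig)-\partial_i(f\partial_yg)=\partial_i(g\partial_yf)-\partial_y(g\partial_if).
$$
Choose the expression in which the inner derivative falls on the factor of lower order. The sum of these terms is then $\sum_j\partial_jY_j$, where $Y$ and $\partial Y$ are tame.

The other terms add up to $J\operatorname{div}u^\sharp+\partial_y(Z\sigma\operatorname{div}u)$. Since $\operatorname{div}u=\mu^2w$, we get
$$J\operatorname{div}u^\sharp+\sum_j\partial_jY_j=\mu^2\big(Jw^\sharp+[Z,J,w]\big).$$
Put $Y_i'=Y_i/J$ for $i=1,2$ and $Y_3'=Y_3+\sum_{i\le2}Y_i'\partial_i\sigma$. Then $J\operatorname{div}Y'=\sum_j\partial_jY_j$. By (3.1), the corrected unknown $U=u^\sharp+Y'$ satisfies the interior equations of Lemma 2.1, with $R_1$ and $\mu^{-1}R_2$ tame.

*Step 4: The boundary.* Since $Zh=0$ at $y=0$, we have $H=a\zeta$ with $\zeta=Z\eta$ and $a=-\nabla_3h=1+D_tu_3$. Let $V=(u_1,u_2)|_{y=0}$. The kinematic condition gives
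$$R_3=\zeta\,\nabla_3u\cdot\mathbf n-Y'\cdot\mathbf n-\sum_{i\le2}[Z,V_i,\partial_i\eta].$$
The trace theorem controls $Y'$ in $L^2$ and $V$ in $H^{N-1}$. In the commutator, at most $N-2$ derivatives are distributed over $\partial V$ and $\partial^2\eta$. By the Moser inequality, the $L^2$ norm of $R_3$ over the time slab is $O(A_t\mathcal N(t))$.

*Step 5: Closing the estimate.* Add up the energies of Lemma 2.1 for all $Z$ and for $(u,q,\eta)$ itself. Let $E_*(t)$ be $\varepsilon^2$ plus the supremum of this sum over $[0,t]$. It controls the tangential derivatives in $\mathcal N$, up to tame terms. For normal derivatives use
$$
\partial_yu_i=\partial_iu_3+\cdots,\quad\partial_yu_3=-\partial_1u_1-\partial_2u_2+\mu^2(u_3-\partial_tq)+\cdots,\quad\partial_yq=-\partial_tu_3+\cdots.\tag{3.2}
$$
The omitted terms remain tame after $N-1$ differentiations. Induction on the number of normal derivatives gives $\mathcal N\lesssim E_*^{1/2}+A_t\mathcal N$, and hence $\mathcal N\lesssim E_*^{1/2}$.

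Lemma 2.1 now gives
$$E_*(t)\le E_*((t-1)_+)+CA_tE_*(t),\qquad E_*(0)\lesssim\varepsilon^2.$$
Iteration proves the estimate.

For higher regularity, fix $\mu$ and argue by induction on the order $N'>N$. The system (3.2) is linear in $\partial_y(u,q)$, with a matrix close to the identity. Solving it exactly recovers normal derivatives without further smallness. Each error term above has at most one factor of order greater than $N'-4$, and its other factors are bounded by the induction hypothesis. The energy inequality of order $N'$ is therefore linear, and all norms remain finite up to $T$. ∎

## 4 The linear problem in the half space

### 4.1 The solution formula

Consider
$$
\Delta\varphi-\mu^2(\varphi_{tt}+\varphi_z)=F\quad(z<0),\qquad\varphi_{tt}+\varphi_z=b\quad(z=0).\tag{4.1}
$$
The sources are equivariant, compactly supported, and zero for $t\le-1$. For any norm $\mathcal Z$ of Section 2.3, put
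$$\|(b,F)\|_{\mathcal Z}=\|b\|_{\mathcal Z}+\int_{-\infty}^0\langle z\rangle e^{-3\mu^2z/5}\|F(z)\|_{\mathcal Z}\,dz.$$

For $\operatorname{Im}\tau<0$ let
$$\omega=(|\xi|^2+\mu^4/4-\mu^2\tau^2)^{1/2},\quad\operatorname{Re}\omega>0,\qquad\kappa=\tau^2-\mu^2/2.$$
The identity
$$\omega^2-\kappa^2=|\xi|^2-\tau^4\tag{4.2}$$
explains why the dispersion relation of surface waves does not depend on $\mu$. Solving the ordinary differential equation in $z$ gives
$$
\hat\varphi(z)=e^{\mu^2z/2}\Big[\frac{e^{\omega z}B}{\omega-\kappa}-\int_{-\infty}^0\mathcal G(z,z')e^{-\mu^2z'/2}\hat F(z')\,dz'\Big],\tag{4.3}
$$
$$
B=\hat b-\int_{-\infty}^0e^{(\omega-\mu^2/2)z'}\hat F(z')\,dz',\qquad\mathcal G(z,z')=\frac12\int_{|z-z'|}^{|z|+|z'|}e^{-\omega s}ds .
$$

The factor $(\omega-\kappa)^{-1}$ is holomorphic in $\operatorname{Im}\tau<0$, with polynomial bounds in $\tau$, $\xi$ and $1/|\operatorname{Im}\tau|$. This is clear if $\operatorname{Re}\kappa\le-\mu^2/4$, and otherwise it follows from (4.2). Thus (4.3) defines a causal solution operator, which reproduces every compactly supported $C^2$ solution. From now on $\tau$ is real, and all symbols are limits from $\operatorname{Im}\tau<0$.

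For $\nu\in\{\mu,2\mu,4\mu,\dots\}$ and $d=(\tau^4+|\xi|^2)^{1/4}$, define
$$\Pi_\mu=\chi_0(d/\mu),\qquad\Pi_\nu=\chi_0(d/\nu)-\chi_0(2d/\nu)\quad(\nu>\mu).$$
Let $\chi_*$ be smooth, equal to $0$ on $[0,0.49]$ and to $1$ on $[0.495,\infty)$. The modulation cutoffs are
$$\Theta_\ell=\chi_*(|\xi|/\mu^2)\sum_\pm\chi_0\Big(\frac{\tau\mp\Lambda}{\delta\ell}\Big).$$
If $\mu\le\ell\le\nu$, then $\nu/3\le\Lambda\le2\nu$ on the support of $\Theta_\ell\Pi_\nu$.

Put $\ell_\nu=\mu$ for $\nu\le8\mu$, and $\ell_\nu=\nu$ otherwise. The *resonant part* of $\Pi_\nu\varphi$ is defined by
$$
\hat\varphi_\nu^{\rm res}=e^{\tau^2z}\,\nu^{-2}\mathcal R_\nu\Big(\hat b-\int_{-\infty}^0e^{(\kappa-\mu^2/2)z'}\hat F(z')\,dz'\Big),\qquad\mathcal R_\nu=\frac{\nu^2\,\Theta_{\ell_\nu}\Pi_\nu}{\omega-\kappa}.\tag{4.4}
$$
We measure dependence on depth by
$$
[\![\varphi]\!]_\nu=\sup_{z\le0}e^{-\mu^2z/3}\Big((1+\nu^2|z|)^{3/5}|\nabla\varphi|_\theta+(1+\nu^2|z|)^{1/5}\nu^2|\varphi|_\theta\Big).
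$$
On the support of $\mathcal R_\nu$ we have $\kappa\ge-\mu^2/50$, and both $\tau^2-\mu^2/3$ and $\kappa+\mu^2/10$ are comparable to $\nu^2$. Therefore
$$
[\![\varphi_\nu^{\rm res}]\!]_\nu\lesssim\mathrm{Av}_\nu\Big(|\mathcal R_\nu b|_\theta+\int_{-\infty}^0e^{-3\mu^2z/5}|\mathcal R_\nu F(z)|_\theta\,dz\Big).\tag{4.5}
$$

### 4.2 The acoustic and elliptic parts

Put $a_0=1-23\delta$. For $K$ as in Lemma 2.3(i),
$$|K|*\langle P\rangle^{-2+22\delta}\lesssim L^{-a_0}\langle P\rangle^{-1-\delta}.\tag{4.6}$$

**Lemma 4.1.** Let $m$ be a $\nu$-symbol, and let $\pi_j$ be a product of $j\le2$ factors from $\{\xi_1,\xi_2,\mu^2,\omega\}$. Set $\gamma_0=1/5$ and $\gamma_1=\gamma_2=3/5$. If $|G|_\theta\le\langle P\rangle^{-2+22\delta}$, then for $s\ge0$
$$
|m\pi_je^{-\omega s}G|_\theta\lesssim\nu^{2j+2a_0}\langle\nu\rangle^C(1+\nu^2s)^{-\gamma_j}e^{\mu^2s/100}\langle P\rangle^{-1-\delta}.
$$

*Proof.* On a dyadic region $|\xi|\sim\lambda\gg\mu\nu$, the function $\omega\sim\lambda$ is real and smooth at scale $(\nu,\lambda)$. By (4.6), this region contributes at most $\langle\nu\rangle^C\lambda^{j+a_0}e^{-\lambda s/C}\langle P\rangle^{-1-\delta}$. The sum over $\lambda\lesssim\nu^2$ is acceptable.

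For $|\xi|\lesssim\mu\nu$, use the rescaled variables $(\nu t,\mu\nu x,\mu\nu s)$, which we again denote by $(t,x,s)$. Then $\omega/(\mu\nu)$ becomes
$$\omega_1=(|\xi|^2+m_0^2-\tau^2)^{1/2},\qquad m_0=\mu/(2\nu)\le\tfrac12.$$
Choose $f\in C_c^\infty(\mathbb R^3)$ with small support and with $\hat f\ne0$ on the relevant frequencies. Up to a smooth compactly supported multiplier, which preserves the bound on $G$, we must study the kernel $K_s$ of $\hat f\omega_1^ie^{-\omega_1s}$ for $i=0,1$.

With $X=(x,s)$, the kernel of $e^{-\omega_1s}$ is $-2\partial_sE$, where $E$ is the retarded Klein–Gordon fundamental solution in three space dimensions. Its Fourier transform in time is
$$\frac{s(1+k|X|)e^{-k|X|}}{2\pi|X|^3},\qquad k=(m_0^2-\tau^2)^{1/2},\quad\operatorname{Re}k\ge0 .$$
Inside the light cone, $E=-m_0J_1(m_0r)/(4\pi r)$, where $r=(t^2-|X|^2)^{1/2}$ and $J_n$ is the Bessel function. Plancherel's theorem and the bound $|J_n(r)|\lesssim r^{-1/2}$ give
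$$
\|K_s(\cdot,x)\|_{L^2_t}\lesssim\langle s\rangle\langle X\rangle^{-2},\qquad|K_s|\lesssim\langle s\rangle|t|^{-5/2}\quad\text{for }|t|\ge4\langle X\rangle .
$$
For $|X|\le2$, the first bound follows directly from the decay of $\hat f$. Hence, on the shell $\langle P\rangle\sim R$,
$$\sup_x\int|K_s|\,dt\lesssim\langle s\rangle(R+s)^{-3/2}.$$

Return to the original variables, apply (4.6) with $L\sim R/(\mu\nu)$, and sum over dyadic $R\ge1$. The coefficient of $\langle P\rangle^{-1-\delta}$ is at most
$$
(\mu\nu)^{j+a_0}\sum_R\frac{R^{2-a_0}(1+\mu\nu s)}{(R+\mu\nu s)^{3/2}}\lesssim(\mu\nu)^{j+a_0}(1+\mu\nu s)^{3/2-a_0}\lesssim\nu^{2j+2a_0}\Big(\frac\mu\nu\Big)^{j+2a_0-3/2}(1+\mu^2s).
$$
To conclude, note that $j+2a_0-\frac32\ge2\gamma_j$ and $(\mu/\nu)^2\le(1+\mu^2s)/(1+\nu^2s)$. ∎

**Proposition 4.2.** If $\|(b,F)\|_{\mathcal X^M}\le1$ and $\mu\le\ell\le\nu$, then
$$[\![\Pi_\nu\varphi-\varphi_\nu^{\rm res}]\!]_\nu\lesssim\nu^{3/2}\langle\nu\rangle^{C-M}\langle P\rangle^{-1-\delta},\tag{4.7}$$
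$$\|(1-\Theta_\ell)\Pi_\nu\nabla\varphi(z)\|_{\mathcal H}\lesssim(\nu/\ell)\,\nu^\delta\langle\nu\rangle^{C-M}e^{\mu^2z/3},\tag{4.8}$$
$$\|\big(\partial_z(\varphi_{tt}+\varphi_z)-F\big)|_{z=0}\|_{\mathcal H}\lesssim1.\tag{4.9}$$

*Proof.* First apply to the sources a cutoff slightly wider than $\Pi_\nu$. This gains $\langle\nu\rangle^{C-M}$ in $\mathcal X^0$. By Lemma 2.3(i) it gains $\nu^\delta\langle\nu\rangle^{C-M}$ in $\mathcal H$, since $\langle P\rangle^{3\delta/2}W^2\in\mathcal H$.

Write $s=|z|+|z'|$. The exponential weights allow a loss of $e^{\mu^2s/10}$ in the kernels.

*Proof of (4.7).* There are three terms.

(1) *The term containing $\mathcal G$.* For $\gamma\in\{\frac15,\frac35\}$,
$$\nu^2\int_{|z-z'|}^{s}(1+\nu^2r)^{-\gamma}dr\lesssim(1+\nu^2|z'|)(1+\nu^2|z|)^{-\gamma}.$$
If $|z|>|z'|$, then $\partial_z\mathcal G=\omega\mathcal G$. If $|z|<|z'|$, then $\partial_z\mathcal G=-\frac12(e^{-\omega|z-z'|}+e^{-\omega s})$, and the right side above is at least $1$. In both cases Lemma 4.1 applies. The factor $1+\nu^2|z'|$ is absorbed by the weight $\langle z'\rangle$ in the source norm.

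(2) *The part of the first term of (4.3) with cutoff $1-\Theta_{\ell_\nu}$.* We claim that
$$\frac{(1-\Theta_{\ell_\nu})\Pi_\nu}{\omega-\kappa}=\nu^{-2}m_1+\nu^{-4}\omega m_2$$
with $\nu$-symbols $m_1,m_2$. Away from $\tau^2=|\xi|$, this follows from (4.2). The support meets that set only when $\nu\le8\mu$ and $|\xi|\le0.495\mu^2$. There $\omega=-\kappa\gtrsim\mu^2$, so the symbol is smooth. The constants are uniform, because the scaling $(\tau,\xi)\mapsto(\tau/\mu,\xi/\mu^2)$ removes $\mu$. Lemma 4.1 applies again.

(3) *The remainder on the support of $\mathcal R_\nu$.* Its kernel contains
$$I(s)=\frac{e^{-\omega s}-e^{-\kappa s}}{\omega-\kappa}=-\int_0^se^{-\omega r}e^{-\kappa(s-r)}dr,\qquad I'=-\kappa I-e^{-\omega s}.$$
For $\nu>8\mu$ we have $\omega,\kappa\sim\nu^2$, so $\nu^2I$ and $I'$ give $\nu$-symbols of size $e^{-\nu^2s/C}$. For $\nu\le8\mu$, the factor $e^{-\kappa(s-r)}$ gives a $\nu$-symbol of size $e^{\mu^2s/20}$. We use Lemma 4.1 and absorb powers of $1+\mu^2s$ in the allowed exponential loss.

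*Proof of (4.8).* We use Lemma 2.3(iv). On the support of $(1-\Theta_\ell)\Pi_\nu$ we have $|\omega-\kappa|\gtrsim\nu\ell$. For $\nu>8\mu$ this follows from (4.2). For $\nu\le8\mu$ it follows by scaling and compactness, since the zero set of $\omega-\kappa$ is $\Sigma$.

The real and imaginary parts of $\omega$ and $(\omega-\kappa)^{-1}$, and the arguments of the cutoffs, are piecewise algebraic of bounded degree. They have $O(1)$ intervals of monotonicity on each line. Thus $(1-\Theta_\ell)\Pi_\nu/(\omega-\kappa)$ has variation $O((\nu\ell)^{-1})$.

Where $\omega$ is imaginary, $|\omega|+|\xi|+\mu^2\lesssim\mu\nu$. So, on the support of $\Pi_\nu$,
$$\operatorname{Var}(e^{-\omega r})\lesssim1+\mu\nu r,\qquad\operatorname{Var}(\pi_1e^{-\omega r})\lesssim\nu^2(1+\mu^2r).$$
The second bound handles the first term of (4.3). It also handles the integrals defining $\mathcal G$, which have length at most $2|z'|$. The first bound handles $\partial_z\mathcal G$ for $|z|<|z'|$, where $r\le2|z'|$. This proves (4.8).

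*Proof of (4.9).* By (4.3), the Fourier transform of the function in (4.9) is
$$(\omega+\kappa)B+(\mu^2/2-\kappa)\hat b.$$
Apply the same variation bounds and sum over $\nu$. ∎

### 4.3 The surface waves and the threshold

**Proposition 4.3.** Let $\mu\le\ell\le\nu$.

(i) For equivariant $G$, we have $\|\mathcal R_\nu G\|_{\mathcal S}\lesssim\nu^{2.9}\langle\nu\rangle^C\|G\|_{\mathcal Y}$. If $\nu>8\mu$, the same holds for $\Theta_\ell\mathcal R_\nu$.

(ii) If $\nu>8\mu$ and $|G|_\theta\le\langle P\rangle^{-2+22\delta}$, then
$$|(1-\Theta_\ell)\mathcal R_\nu G|_\theta\lesssim\nu^{2a_0}(\nu/\ell)^{1.1}\langle\nu\rangle^C\langle P\rangle^{-1-\delta}.$$

(iii) $\|\Theta_\ell\Pi_\nu G\|_{\mathcal W}\lesssim(\nu/\ell)\|\Pi_\nu G\|_{\mathcal W}$.

*Proof.* Let $\nu>8\mu$. By (4.2),
$$\mathcal R_\nu=\sum_\pm m_\pm\frac{\nu}{\tau\mp\Lambda-i0}\tag{4.10}$$
with $\nu$-symbols $m_\pm$. Up to these symbols, this is the operator of Lemma 2.4 with $\Lambda_0=\pm\Lambda$ and $\vartheta=\mathbf 1_{t>0}$. Multiplication by $\Theta_\ell$ mollifies $\vartheta$ at scale $1/\ell$. This proves (i).

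In (ii) we have instead $|\vartheta(t)|\lesssim\langle\ell t\rangle^{-n}$ for every $n$. By (2.3), the kernel is dominated by averages over the boxes $|t|\le2^j/\nu$, $|x|\le2^j/\nu^2$, with coefficients $2^{2j}\langle2^j\ell/\nu\rangle^{-10}$. Now (4.6) gives (ii), since $2-a_0<1.1$.

For (iii) the coefficients have an additional factor $\ell/\nu$, so their sum is $O(\nu/\ell)$.

Now let $\nu\le8\mu$. Then (iii) concerns a $\nu$-symbol, and only (i) remains. Rescale the symbol to $\mu=1$. For $\kappa\ne0$,
$$
\frac1{\omega-\kappa}=\frac{2\kappa_+}{|\xi|^2-(\tau-i0)^4}+\frac2\pi\int_0^\infty\frac{k^2}{k^2+\kappa^2}\,\frac{dk}{|\xi|^2+\frac14+k^2-(\tau-i0)^2}.
$$
Indeed, the last term equals $(\omega+|\kappa|)^{-1}$. The identity holds as a distribution in $\xi$ for each such $\tau$. It may be integrated in $\tau$ on the support of $\mathcal R_\nu$, because $\omega+\kappa$ is uniformly Hölder continuous and the Cauchy integrals arising from (4.2) are therefore uniformly bounded.

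The part $k\ge k_0$, with $k_0$ a large constant, is a smooth symbol, and can be put in the form (4.10). Each remaining denominator gives an operator of Lemma 2.4, with $\Lambda_0=\pm\Lambda$ or $\Lambda_0=\pm(|\xi|^2+\frac14+k^2)^{1/2}$, uniformly for $k\le k_0$.

The coefficients $\kappa_+$ and $k^2/(k^2+\kappa^2)$ depend only on $\tau$. After localization, two integrations by parts bound their kernels by $C\langle t\rangle^{-2}$ and $Ck\langle kt\rangle^{-2}$. By Lemma 2.3(ii) they act boundedly on $\mathcal S$, at any time scale. Integrating in $k$ completes the proof. ∎

## 5 Decay estimates and global existence

### 5.1 Reduction to the half space

Consider a smooth solution on $[0,T]$, extended to $t<0$ as in Section 3. Extend $\phi$ above the surface by
$$\bar\phi(t,x,\eta+s)=\sum_{i=1}^{N+3}c_i\,\phi(t,x,\eta-s/i),\qquad0\le s\le\tfrac12,$$
where $\sum_ic_i(-1/i)^k=1$ for $0\le k\le N+2$. Define $\bar u,\bar q,\bar w$ by (1.3), and put
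$$Q=|\bar u|^2,\qquad r=\Delta\bar\phi-\mu^2\bar w.$$
For $t\ge0$, the function $r$ vanishes in $\mathcal D_t$ and $\bar w$ vanishes on the surface.

In $z\le0$, the function $\bar\phi$ solves (4.1) with sources $(-\partial_tQ|_{z=0}+b_1,\ \mu^2\partial_tQ+F_1)$, where
$$b_1=\big(\bar w-\tfrac12\bar u\cdot\nabla Q\big)\big|_{z=0},\qquad F_1=\tfrac12\mu^2\bar u\cdot\nabla Q+r .$$

Let $\mathcal E$ extend functions past $t=T$ by a similar reflection, using their values on $[T-1,T]$ and cutting off before $T+1$. Let $\varphi$ be the solution (4.3) with
$$(b,F)=\big(-\partial_t\mathcal EQ|_{z=0},\ \mu^2\partial_t\mathcal EQ\big)+\mathcal E(b_1,F_1).$$
By causality, $\varphi=\bar\phi$ for $t\le T$. Define
$$\mathcal B(T)=\sup_\nu p_\nu^{-1}\big\|[\![\Pi_\nu\varphi]\!]_\nu\big\|_{\mathcal S},\qquad p_\nu=\nu^{3/2}\langle\nu\rangle^{-20}.$$
The sources are compactly supported and depend continuously on $T$. By Section 4, $\mathcal B$ is finite and continuous. The bounds (5.5) below, which use only the data, give $\mathcal B(0)\lesssim\varepsilon$.

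**Proposition 5.1.** Let $A_0$ be small and $\varepsilon\le\varepsilon_1\ll A_0$. Assume that
$$\mathcal B(T)\le\varepsilon_1,\qquad A^*(T):=\sup_{0\le t\le T}\Big(A(t)+\frac1{\log(2+t)}\int_{-1}^tA\Big)\le A_0 .$$
Then $A^*(T)\lesssim\varepsilon_1$ and $\mathcal B(T)\lesssim\varepsilon+\varepsilon_1^2$.

The proof occupies the next three subsections.

### 5.2 Pointwise bounds

Summation over $\nu$ gives a function $\Phi(P)$ with $\|\Phi\|_{\mathcal S}\lesssim\varepsilon_1$ such that, for $z\le0$ and $|\alpha|\le6$,
$$
\langle z\rangle^{3/5}|\partial^\alpha_{t,x}\nabla\varphi|_\theta+\langle z\rangle^{1/5}|\partial^\alpha_{t,x}\varphi_t|_\theta\le e^{\mu^2z/3}\Phi.\tag{5.1}
$$
The low frequency sums converge because $\frac32>\frac65$ and $\frac12>\frac25$.

For $t\ge0$ we have $\eta=-\phi_t-\frac12|u|^2$ on the surface. Moving between $z=\eta$ and $z=0$ changes $\bar\phi_t$ and $\bar u$ by $O(A_0|\eta|)$. Hence $|\eta|\lesssim\Phi$, and also $|u|+|q|\lesssim\Phi$ in $0\le z\le\eta$.

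For small $A_0$, Proposition 3.1 and Sobolev's inequality bound $N-4$ derivatives of $(u,\eta)$ by $C\varepsilon\langle t\rangle$, with an additional factor $e^{\mu^2y/2}$ for $u$. The same bound holds for $q$ in $y\ge-2$, because $\nabla q=-D_tu$ and $q=\eta$ on the surface.

Choose $N$ so that $(M+10)/(N-4)\le\delta/8$, and interpolate on unit boxes in $(t,x,y,\theta)$. For all derivatives of order $|\alpha|\le M+10$ we obtain
$$
\begin{aligned}
|\partial^\alpha u|&\lesssim\varepsilon_1\langle P\rangle^{\delta/4}W\langle y\rangle^{-1/2}e^{\mu^2y/3},\\
|\partial^\alpha\eta|+\mathbf 1_{y\ge-2}|\partial^\alpha q|&\lesssim\varepsilon_1\langle P\rangle^{\delta/4}W .
\end{aligned}\tag{5.2}
$$
The extensions obey the corresponding bounds with one derivative fewer. Taylor's formula now shows, together with the derivatives we need, that
$$\eta=-\varphi_t|_{z=0}+O(\varepsilon_1^2\langle P\rangle^\delta W^2)\qquad(0\le t\le T).\tag{5.3}$$

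Up to errors of the same size, each quantity in $A(t)$ is a derivative of $\nabla\varphi$ or $\varphi_t$ at a point with $z\le0$. We eliminate $\partial_z^2\varphi$ by (4.1) and apply (5.1). This gives
$$A(t)\lesssim\sup_x\Phi+\varepsilon_1\langle t\rangle^{-3/2},$$
and hence $A^*(T)\lesssim\varepsilon_1$.

### 5.3 The sources

We claim that
$$
\|(b,F)\|_{\mathcal X^M}+\|F(0)\|_{\mathcal X^0}+\|\mathcal E(b_1,F_1)\|_{\mathcal X^M}+\|\langle P\rangle^\delta\mathcal E(b_1,F_1)\|_{\mathcal Y}\lesssim\varepsilon+\varepsilon_1^2.\tag{5.4}
$$

For $t\le0$, use (1.4) and the relation $\Delta\partial_t^j\phi=\mu^2\partial_t^jw$ at $t=0$. Together with their derivatives,
$$
|b|+|b_1|\lesssim\varepsilon\langle x\rangle^{-2+\delta},\qquad|F|+|F_1|\lesssim\varepsilon\langle x\rangle^{-2+\delta}\big(\mathbf 1_{z\ge-2}+\mu^2e^{\mu z}\big).\tag{5.5}
$$
These bounds suffice, since $\int\mu^2\langle z\rangle e^{2\mu z/5}dz\lesssim1$.

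Let $0\le t\le T$. By (5.2), the derivatives of $Q$ are $O(\varepsilon_1^2\langle P\rangle^{\delta/2}W^2\langle z\rangle^{-1}e^{2\mu^2z/3})$. The depth integral in the source norm is then bounded by
$$\mu^2\int_{-\infty}^0e^{(2/3-3/5)\mu^2z}dz\lesssim1.\tag{5.6}$$

The term $\bar u\cdot\nabla Q$ is cubic. The term $r$ is supported in $\eta\le z\le0$ and vanishes to high order at $z=\eta$. Its derivatives therefore gain a factor $\eta^2$, and it is cubic too. Cubic terms satisfy the $\mathcal Y$ bound because $\langle P\rangle^{2\delta}W^3\in\mathcal Y$.

Finally, $\bar w|_{z=0}=-\eta\int_0^1\bar w_z(s\eta)\,ds$ is quadratic. This completes the $\mathcal X^M$ and $\mathcal X^0$ bounds. More precisely,
$$\bar w|_{z=0}=-\eta\,\partial_z(\varphi_{tt}+\varphi_z)|_{z=0}+O(\varepsilon_1^3\langle P\rangle^\delta W^3).$$
By (5.3) and (4.9), the two factors are $O(\varepsilon_1)$ in $\mathcal W$ and $\mathcal H$ respectively. Lemma 2.3(iii) gives the remaining bound. The operator $\mathcal E$ is bounded in all these norms, so (5.4) follows.

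By (4.7), the nonresonant part of $\varphi$ contributes $O(\varepsilon+\varepsilon_1^2)$ to $\mathcal B(T)$. By (4.5), it remains to estimate $\mathcal R_\nu$ applied to the sources. Write
$$\mathcal EQ=\mathbf 1_{t\le T}|\nabla\varphi|^2+Q',$$
with $Q'$ supported in $[T,T+1]$. By (2.2), $\langle P\rangle^\delta Q'$ is $O(\varepsilon_1^2e^{2\mu^2z/3})$ in $\mathcal Y$.

Proposition 4.3(i) handles $Q'$ and $\mathcal E(b_1,F_1)$. For large $\nu$, first project these sources to $|\xi|\sim\nu^2$. Their $M$ derivatives in $x$ give a factor $\nu^{-M}$ in the norm $\|\langle P\rangle^{-1}\cdot\|_{\mathcal Y}$. Hölder's inequality with the norm $\|\langle P\rangle^\delta\cdot\|_{\mathcal Y}$ then gives $\nu^{-M\delta/2}$ in $\mathcal Y$, which suffices for large $M$.

### 5.4 The quadratic term

In view of (5.6), we need only prove that, for each $z\le0$,
$$
\|\mathcal R_\nu\partial_t(\mathbf 1_{t\le T}|\nabla\varphi(z)|^2)\|_{\mathcal S}\lesssim\varepsilon_1^2p_\nu e^{2\mu^2z/3}.\tag{5.7}
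$$
In this subsection $\alpha$ and $\beta$ denote dyadic frequencies. Put $u_\alpha=e^{-\mu^2z/3}\Pi_\alpha\nabla\varphi(z)$.

For $\alpha\ge16$, the bounds (4.7), (4.10) and Bernstein's inequality give the crude estimate $|u_\alpha|_\theta\lesssim\varepsilon_1\alpha^{C-M}\langle t\rangle$. Interpolating with $\mathcal B(T)\le\varepsilon_1$ by Lemma 2.3(iii), we get for all $\alpha$
$$\|u_\alpha\|_{\mathcal W}\lesssim\varepsilon_1\alpha^{3/2}\langle\alpha\rangle^{(C-M)\delta/4}.\tag{5.8}$$
We fix $M$ so large that (4.8) and (5.8) absorb all the high frequency losses below.

Consider $u_\alpha\cdot u_\beta$ with $\beta\le\alpha$. This is an equivariant scalar. In view of its spatial frequencies, it contributes to (5.7) only if $\alpha\gtrsim\nu$. Set
$$\ell=\min(\beta,\nu,1),\qquad u^{\rm lo}=\Theta_\ell u,\qquad u^{\rm hi}=(1-\Theta_\ell)u,\qquad f=\chi_0\Big(\frac{-i\partial_t}{\delta\ell}\Big)\mathbf 1_{t\le T}.$$
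Then $\mathbf 1_{t\le T}\,u_\alpha\cdot u_\beta=f\,u_\alpha^{\rm lo}\cdot u_\beta^{\rm lo}+G$, where
$$
G=(\mathbf 1_{t\le T}-f)\,u_\alpha\cdot u_\beta+f\,\big(u_\alpha\cdot u_\beta^{\rm hi}+u_\alpha^{\rm hi}\cdot u_\beta^{\rm lo}\big).
$$
For the first term of $G$, use (2.2) and $\|\mathbf 1_{t\le T}-f\|_{L^1}\lesssim1/\ell$. For the others use (4.8), (5.8), Proposition 4.3(iii) and Lemma 2.3(iii). Apart from a large negative power of $\langle\alpha\rangle$, we obtain
$$
\|G\|_{\mathcal Y}\lesssim\varepsilon_1^2\Big(\frac{(\alpha\beta)^{3/2}}\ell+\frac{\alpha^{3/2}\beta^{1+\delta}}\ell+\frac{\alpha^{1+\delta}\beta^{5/2}}{\ell^2}\Big)\lesssim\varepsilon_1^2\,\alpha\beta^\delta\Big(\frac\beta\ell\Big)^2.\tag{5.9}
$$

Next, $f\,u_\alpha^{\rm lo}\cdot u_\beta^{\rm lo}$ is annihilated by $\Theta_\ell\mathcal R_\nu$, and by $\mathcal R_\nu$ itself if $\nu\le8\mu$. Otherwise there would be frequencies $\xi=\xi'+\xi''$, each with $\Lambda\ge\ell/3$, such that
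$$|\pm\Lambda(\xi)\pm\Lambda(\xi')\pm\Lambda(\xi'')|\le8\delta\ell.$$
But the sides $r_1\le r_2\le r_3$ of a triangle satisfy
$$\sqrt{r_1}+\sqrt{r_2}-\sqrt{r_3}\ge\sqrt{r_1}+\sqrt{r_2}-\sqrt{r_1+r_2}\ge(2-\sqrt2)\sqrt{r_1},$$
and the other choices of sign give no smaller absolute value. So the left side is at least $\ell/6$, a contradiction.

These operations are legitimate. Since $\varphi=0$ for $t\le-1$, each $u_\alpha$ decays rapidly as $t\to-\infty$. For fixed $\mu$ and $T$, the products above therefore lie in $\mathcal Y$, and the sum over $\alpha,\beta$ converges there.

Consequently, for $\nu>8\mu$,
$$
\mathcal R_\nu(\mathbf 1_{t\le T}\,u_\alpha\cdot u_\beta)=\Theta_\ell\mathcal R_\nu G+(1-\Theta_\ell)\mathcal R_\nu(\mathbf 1_{t\le T}\,u_\alpha\cdot u_\beta).\tag{5.10}
$$
For $\nu\le8\mu$ the left side equals $\mathcal R_\nu G$. The derivative $\partial_t$ supplies a factor $\nu$. Proposition 4.3 and (5.9) give
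$$
\begin{aligned}
\|\mathcal R_\nu\partial_t(\mathbf 1_{t\le T}\,u_\alpha\cdot u_\beta)\|_{\mathcal S}
&\lesssim\varepsilon_1^2\langle\alpha\rangle^{-50}\Big(\nu^{3.9}\alpha\beta^\delta(\beta/\ell)^2+\nu^{1+2a_0}(\nu/\ell)^{1.1}(\alpha\beta)^{3/2}\Big)\\
&\lesssim\varepsilon_1^2\,\nu^{1.9}\alpha\beta^\delta\langle\alpha\rangle^{-40}.
\end{aligned}\tag{5.11}
$$
Summing over $\beta\le\alpha$ and $\alpha\gtrsim\nu$ proves (5.7), and with it Proposition 5.1. ∎

### 5.5 Proof of Theorem 1.1

Take $\varepsilon_1=C_0\varepsilon$ with $C_0$ large, and then take $\varepsilon_0$ small. By continuity, the hypotheses of Proposition 5.1 hold throughout the life of a maximal smooth solution.

If the lifespan were finite, Proposition 3.1 would give smooth compatible data at the final time. They would have bounded support and satisfy $\partial_zh\le-\frac12$, so Lemma 2.2 would continue the solution. Hence the solution is global.

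The stated bounds were obtained in Section 5.2. Uniqueness is proved at the end of Section 6.1. ∎

## 6 The incompressible limit

### 6.1 Comparison on long time intervals

By Section 5.2, uniformly in $t$ and $\mu$,
$$
\langle y\rangle^{3/5}\|u(t,\cdot,y)\|_{L^2}+\langle y\rangle^{1/5}\|(q,w)(t,\cdot,y)\|_{L^2}\lesssim\varepsilon e^{\mu^2y/3}.\tag{6.1}
$$
Similar bounds hold for the extensions. By the Arzelà–Ascoli theorem, along a sequence $\mu\to0$ the flattened solutions converge in $C^4_{\rm loc}$ to a global solution $(u^0,q^0,\eta^0)$ of (1.2) with $\mu=0$. It has data $(\eta_0,u_0)$. It inherits (6.1), and its norm $A^0(t)$ obeys the same bounds as $A(t)$.

Now fix any $\mu$ and drop the superscript. On $\mathcal D^0_t$ put
$$U=u^0-\bar u,\qquad H=q^0-\bar q,\qquad\zeta=\eta^0-\eta.$$
These satisfy the system of Lemma 2.1 for the incompressible flow, with
$$R_1=-U\cdot\nabla\bar u,\qquad R_2=-\mu^2\bar w-r,\qquad|R_3|\lesssim A|\zeta|,$$
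$$V=(\bar u_1,\bar u_2)|_{z=\eta^0},\qquad a=1-\int_0^1\bar q_z(\eta+s\zeta)\,ds .$$
The fluxes at infinity vanish by (6.1).

In $\mathcal D_t^0$, the function $r$ is supported in $\eta\le z\le\eta^0$, where $|r|\lesssim A|\zeta|$. Thus $\int|Hr|\lesssim A\|\zeta\|_2^2$. By (6.1),
$$\mu^2\int|\bar wH|\lesssim\mu^2\int_{-\infty}^1\langle z\rangle^{-2/5}e^{\mu^2z/3}dz\lesssim\mu^{4/5}.$$
Hence $E'\lesssim(A+A^0)E+\mu^{4/5}$. Also $E(0)\lesssim d_\mu$, where (1.4) controls the region between the two initial surfaces. With $D=\mu+d_\mu$, Gronwall's inequality gives
$$\|U(t)\|_{L^2}+\|\zeta(t)\|_{L^2}\lesssim D^{2/5}\langle t\rangle.\tag{6.2}$$

We may assume $D\le1$. Put $t_0=D^{-1/5}$. For $t\le2t_0$, interpolate (6.2) with the uniform Lipschitz bounds, and for $t\ge t_0$ use the decay of both solutions. This proves the $L^\infty$ estimates of Theorem 1.2(a), and the $L^2$ estimate for $t\le2t_0$.

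The same comparison applies to two smooth solutions with equal $\mu>0$ and equal data. In that case $R_2=\mu^2U\cdot\nabla H-r$, with $\nabla H$ bounded. So $E'\le CE$ as long as $\zeta$ is small, and uniqueness follows.

### 6.2 Large times

**Lemma 6.1.** There are $g^\mu_\pm\in L^2$, bounded uniformly in $\mu$, such that for $t\ge0$ and $\lambda>0$
$$
\Big\|\eta^\mu(t)-\sum_\pm e^{\pm it\Lambda}g^\mu_\pm\Big\|_{L^2}\lesssim\langle t\rangle^{-\delta/2}+\mu^{1/2},\qquad\|\mathbf 1_{\Lambda\le\lambda}\,g^\mu_\pm\|_{L^2}\lesssim\lambda^{1/2}.
$$
This includes the limit solution, with $\mu=0$.

*Proof.* It suffices to prove the bounds for $\mu>0$ and $t\le T$, with profiles that may depend on $T$. We then take weak limits as $T\to\infty$, and along our sequence $\mu\to0$.

By (5.3), we may replace $\eta$ by $-\varphi_t|_{z=0}$. The blocks $\nu\le8\mu$ are $O(\mu^{1/2})$ in $L^2_x$. The terms estimated by (4.7) or by Proposition 4.3(ii) sum to $O(\langle P\rangle^{-1-\delta})$, which is $O(\langle t\rangle^{-\delta})$ in $L^2_x$.

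By (4.4), (4.10) and (5.10), each remaining term is a multiple of a $\nu$-symbol applied to an integral as in Lemma 2.4, with $\Lambda_0=\pm\Lambda$. The function $\vartheta$ is either $\mathbf 1_{t>0}$ or its mollification at scale $1/\ell$. In the first case set $\ell=\min(\nu,1)$.

Replacing $\vartheta$ by $1$ produces a free wave with $\Lambda\sim\nu$. For $s\le t/2$ we have $|\vartheta(t-s)-1|\lesssim\langle\ell t\rangle^{-1}$. For $s\ge t/2$ we use half of the gain $R^{-\delta}$ in the proof of Lemma 2.4. So the $L^2_x$ bound for the error gains a factor $\langle\ell t\rangle^{-\delta/2}$. The $\nu$-symbol preserves this gain, because $\nu\ge\ell$.

The factors $\nu^{1.9}\beta^\delta$ in (5.11), and $\nu^{2.9}$ for the other sources, absorb the loss $\ell^{-\delta/2}$. They also absorb the factor $\nu^{-1}$ that arises in passing from $\nu^2\varphi$ to $\varphi_t$. The free waves in block $\nu$ have total norm $O(\nu^{1/2}\langle\nu\rangle^{-20})$, which gives the second estimate. ∎

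Put $g_\pm=g^\mu_\pm-g^0_\pm$. For $\Lambda\ge2/t_0$,
$$\frac1{t_0}\int_{t_0}^{2t_0}|e^{it\Lambda}\hat g_++e^{-it\Lambda}\hat g_-|^2dt\ge\tfrac12\big(|\hat g_+|^2+|\hat g_-|^2\big).$$
Together with (6.2) and Lemma 6.1, this yields
$$\|g_\pm\|_{L^2}\lesssim D^{2/5}t_0+t_0^{-\delta/2}+\mu^{1/2}\lesssim D^{\delta/10}.$$
A second application of Lemma 6.1 gives $\|\eta^\mu(t)-\eta^0(t)\|_{L^2}\lesssim D^{\delta/10}$ for all $t\ge t_0$. Theorem 1.2(a) is proved. ∎

### 6.3 Construction of the initial data

As in [LL, Lu], we solve an elliptic system for the time derivatives at $t=0$. We close the system in a way that forces exponential decay beyond the acoustic length $1/\mu$.

*Step 1: A weighted Dirichlet problem.* In the half space $y\le0$, let $r$ be the distance to $e_3$, and let $1<a<2$. The first Dirichlet eigenvalue of the hemisphere is $2>a(a-1)$. So there is a smooth positive function $g$ on the closed lower hemisphere with $-\Delta_{S^2}g-a(a-1)g=1$. Equivalently, $\Delta(r^{-a}g)=-r^{-a-2}$.

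For a small $c_1>0$ and all $0\le m\le1$, the function $\varpi=e^{-c_1mr}r^{-a}g$ then satisfies
$$(m^2-\Delta)\varpi\gtrsim(r^{-2}+m^2)\varpi.$$
Let $\mathcal C^k$ be the space with norm
$$\sup_X\varpi(X)^{-1}\sum_{l\le N_0}\|\Omega^lf\|_{C^{k,1/2}(B_1(X)\cap\{y\le0\})}.$$
By the maximum principle and Schauder estimates, the problem
$$(\Delta-m^2)Y=(r^{-2}+m^2)f,\qquad Y|_{y=0}=f'$$
has a solution with $\|Y\|_{\mathcal C^k}\lesssim\|f\|_{\mathcal C^{k-2}}+\|f'\|_{\mathcal C^k}$, uniformly in $m$.

*Step 2: Compatibility of finite order.* Take $a=2-\delta$, $n=2N_0$ and $s\gg n^2$. Let $K\ge2/c_1$ be a large constant, and put $m=K\mu$, where $\mu\le\mu_*=1/K$. Multiply $\eta_0$ and $\psi_0$ by $\chi_0(\mu|x|)$, and flatten the resulting initial domain as in Section 3.

We seek $\phi_j\in\mathcal C^{s-j}$, representing the Eulerian derivatives $K^{-j}\partial_t^j\phi|_{t=0}$. Differentiating the equations in time gives, for $0\le j<n$,
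$$\Delta\phi_j=m^2\phi_{j+2}+m^2K^{-2}\partial_y\phi_j+\cdots,$$
with boundary conditions
$$\phi_0=\psi_0,\qquad\phi_1=-K^{-1}\eta_0+\cdots,\qquad\phi_j=-K^{-2}\partial_y\phi_{j-2}+\cdots\quad(2\le j<n).$$
Here time derivatives of $\eta$ have been eliminated by the kinematic condition, and the omitted terms are at least quadratic.

In the interior, the omitted terms contain $\partial^k\phi_i$ only for $k+i\le j+2$. They have either a factor $\mu^2$, or a coefficient $O(\varepsilon_*r^{-2})$ coming from the flattening. On the boundary they contain $\partial^k\phi_i$ only for $k+i\le j$.

Put $Y_i=\sum_{j\le i}\binom ij(-1)^{i-j}\phi_j$, and close the system by requiring $Y_n=Y_{n+1}=0$. The principal part $\Delta\phi_j=m^2\phi_{j+2}$ becomes
$$(\Delta-m^2)Y_i=m^2(2Y_{i+1}+Y_{i+2}),\qquad0\le i<n.$$
With given sources and Dirichlet data, Step 1 solves this triangular system in $\prod_i\mathcal C^{s-i}$, with bounds independent of $m$ and $K$.

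Choose $K$ large, and then $\varepsilon_*$ small. The contraction principle solves the full system. The solution is compatible to order $n-2$. It satisfies (1.4) with $\varepsilon=C\varepsilon_*\le\varepsilon_0/2$, since $\varpi\lesssim\langle X\rangle^{-a}e^{-2\mu|X|}$.

To compare $\phi_0$ with the harmonic potential of $u_0$, apply Step 1 with $m=0$ and exponent $a-\frac14$. The errors are $O(\mu^2\varpi)$ in the interior, together with truncation errors in $|x|\ge1/\mu$. All are $O(\mu^{1/4})$ in the corresponding norms. So the difference of the flattened potentials and its gradient are $O(\mu^{1/4}\langle X\rangle^{-a+1/4})$. Since $a-\frac14>\frac32$, we get $d_\mu\lesssim\mu^{1/4}$.

*Step 3: Compatibility of all orders.* Fix $\mu$. Approximate $(\phi,q)|_{t=0}$ by smooth functions of bounded support, in the norm with weight $e^{-3\mu|X|/2}$, with $s-2$ derivatives and $N_0$ rotations.

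By (2.1), we can restore the compatibility conditions one at a time. At each step we add to $\phi$ or $q$ a term $y^kf_k(x)$, cut off near $y=0$. The $f_k$ have a common compact support, because the state of rest is compatible.

The corrections up to order $n-2$ tend to zero as the approximation improves. By Borel's construction, the sum of the others can be made arbitrarily small in $C^{n-2}$. For fixed $\mu$, the quantities in (1.4) depend continuously on the data in these norms. We thus obtain admissible data of size $\varepsilon_0$ with $d_\mu\lesssim\mu^{1/4}$. This proves Theorem 1.2(b). ∎
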